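\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{W^{1}_{\infty}}
\newcommand{\Wd}{\dot W^{1}_{\infty}}
\newcommand{\g}{\mathfrak{g}}
\begin{document}
\title{Universality at the endpoint of the Sobolev scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the isomorphism class of $\W$ on every Carnot group whose second layer has dimension at least two, and on every separable infinite-dimensional Banach space. It is always Johnson's universal dual space. Hence $\W$ fails the approximation property, the Lipschitz-free space has no finite cotype, and the Wasserstein space contains every finite metric space almost isometrically.
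\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
How close is $\W$ to $L_\infty$? Real interpolation does not distinguish them. On $\R^n$ this is the theorem of DeVore and Scherer \cite{DS}, which Badr \cite{Ba} extended to spaces with a doubling measure and a Poincar\'e inequality. On a Carnot group, for example, the $K$-functional of $f$ for the couple $(W^1_1,\W)$ is comparable to that of $|f|+|\nabla f|$ for $(L_1,L_\infty)$. We show that on many of these spaces $\W$ is nevertheless as large as the dual of a separable Banach space can be.

For a metric space $X$, let $\W(X)$ be the space of bounded Lipschitz functions and $\Wd(X)$ the space of Lipschitz functions modulo constants. Let $\U$ be the $\ell_\infty$-sum of a dense sequence of finite-dimensional normed spaces. Johnson \cite{Jo} proved that $\U$ contains a complemented copy of the dual of every separable Banach space.

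\begin{thm}\label{A}
Let $G$ be a Carnot group whose second layer has dimension at least two. Then $\W(G)$ and $\Wd(G)$ are isomorphic to $\U$. More generally, let $X$ be a separable metric space.
\begin{itemize}
\item[1.] If $G$ is a tangent cone of $X$, then $\W(X)$ and $\Wd(X)$ are isomorphic to $\U$.
\item[2.] If $G$ is an asymptotic cone of $X$, then $\Wd(X)$ is isomorphic to $\U$.
\end{itemize}
\end{thm}

The smallest such group has dimension five. Other examples are the product of two Heisenberg groups, the complex and quaternionic Heisenberg groups, and the free nilpotent groups of step at least two on three or more generators. A variant of the construction applies to Banach spaces.

\begin{thm}\label{B}
If $X$ is a separable infinite-dimensional Banach space, then $\W(X)$ and $\Wd(X)$ are isomorphic to $\U$.
\end{thm}

Thus the spaces of Lipschitz functions on $\ell_2$, on $\ell_1$, on $c_0$ and on a five-dimensional nilpotent group are all isomorphic. We write $\F(X)$ for the Lipschitz-free space, the natural predual of $\Wd(X)$.

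\begin{cor}\label{C}
Let $X$ be as in Theorem \ref{A} or Theorem \ref{B}.
\begin{itemize}
\item[1.] $\Wd(X)$ has neither the approximation property nor the Dunford--Pettis property.
\item[2.] $\F(X)$ has no finite cotype. For every $\varepsilon>0$, every finite metric space embeds with distortion $1+\varepsilon$ into the $1$-Wasserstein space over $X$.
\item[3.] For $1\le p_1<p<p_2\le\infty$, some Lipschitz map $X\to L_p(0,\infty)$ is not the sum of a Lipschitz map into $L_{p_1}$ and a Lipschitz map into $L_{p_2}$. In particular, the spaces $\Wd(X;L_p)$ do not form an interpolation scale.
\end{itemize}
\end{cor}

The question behind these results comes from Hardy spaces. For them, interpolation at the $L_\infty$ endpoint survives a change of density, and this underlies Bourgain's theorem that $L_1/H^1_0$ has cotype $2$ \cite{Bo1}. It is natural to ask whether Sobolev spaces behave in the same way. Kislyakov \cite{Ki} showed that $C^1$ in two variables is not isomorphic to a space $C(K)$, and Naor and Schechtman \cite{NS} showed that $\F(\R^2)$ does not embed into $L_1$. In the positive direction, $C^1$ on a torus has the Dunford--Pettis property \cite{Bo2}. Moreover $BV(\R^n)$ has the bounded approximation property \cite{ACPP}, and so does $\F(X)$ for every doubling $X$ \cite{LP}.

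The closest earlier results are the following. Bourgain \cite{Bo3} proved that $\F(\ell_1)$ has no finite cotype, and asked what happens over the plane. Andoni, Naor and Neiman \cite{ANN} embedded the $1/p$-snowflake of every finite metric space into the $p$-Wasserstein space over $\R^3$ for $p>1$; their method does not reach $p=1$. We know of no earlier doubling space with the properties in item 2 of Corollary \ref{C}, nor of that statement for Hilbert space. On the isomorphism problem, Candido, C\'uth and Doucha \cite{CCD} compared Euclidean spaces and Carnot groups with their lattices, and $\ell_p$ with $L_p$. Candido and Kaufmann \cite{CK} treated $C(K)$ spaces. Theorem \ref{B} completes this classification for separable infinite-dimensional Banach spaces.

We do not settle Bourgain's question for $\R^n$ with $n$ fixed, nor its analogue for the real Heisenberg groups. The Appendix shows where the construction stops. Our results do imply that no positive answer can follow from doubling, the Poincar\'e inequality and the interpolation theorem alone, since Carnot groups have all three.

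Both theorems come from one statement: for each finite metric space $V$, the space $\Wd(V)$ is complemented in $\Wd(X)$ with a constant independent of $V$. We represent the points of $V$ by disjoint curves, any two of which come as close as their distance in $V$ allows. Drawing a finite metric space with curves is an idea we take from \cite{ANN}. The difficulty is that the curves are long, so transport along them is expensive. We therefore superpose $m$ copies of the picture at separated scales. The costs of jumping between curves add up to order $m$, while the costs of moving along them add up only to order $\sqrt m$. In a Carnot group the superposition is possible because a vertical displacement lengthens a horizontal curve only to fourth order. The same fact underlies Li's work on Markov convexity \cite{Li}.

Section 2 collects the tools we quote, and section 3 reduces the theorems to the finite statement. Section 4 contains the main construction. Sections 5, 6 and 7 prove Theorem \ref{A}, Theorem \ref{B} and Corollary \ref{C}. Section 8 treats H\"ormander vector fields and nilpotent groups.

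\section{Preliminaries}
All vector spaces are real, and finite metric spaces have at least two points. The norm of $\Wd(X)$ is the Lipschitz constant $\Lip(f)$, and that of $\W(X)$ is $\|f\|_\infty+\Lip(f)$. The space $\F(X)$ is the completion of the finitely supported measures of total mass zero under the norm $\sup\{\int f\,d\mu:\Lip(f)\le1\}$. The $1$-Wasserstein distance between two probability measures is the norm of their difference.

We write $Y\prec Z$ if there are bounded linear maps $E:Y\to Z$ and $T:Z\to Y$ with $TE=I$. This means that $Y$ is isomorphic to a complemented subspace of $Z$.

\subsection{Linear extension}
\begin{thm}[Lee--Naor \cite{LN}]\label{ext}
Let $S$ be a compact subset of a metric space $X$, such that every ball of $S$ is covered by $\lambda$ balls of half the radius. There is a linear operator which extends Lipschitz functions from $S$ to $X$ and multiplies Lipschitz constants by at most $C(\lambda)$. Each value of the extension is an average of values taken on $S$.
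\end{thm}
For a bi-Lipschitz image of a subset of $\R^3$, or of a Carnot group, $\lambda$ is controlled by the group and the distortion.

\subsection{Johnson's space}
Fix finite-dimensional normed spaces $F_1,F_2,\dots$, each repeated infinitely often, such that every finite-dimensional normed space is within Banach--Mazur distance $2$ of one of them. Put $\U=(\bigoplus F_n)_{\ell_\infty}$. This space is the dual of a separable space and is isometric to $\ell_\infty(\U)$. Every $\ell_\infty$-sum of a sequence of finite-dimensional spaces is $\prec\U$. The next lemma is standard; see \cite{Jo,CCD}.

\begin{lem}\label{soft}
\begin{itemize}
\item[1.] Let $X$ be separable, and let $V_1\subset V_2\subset\cdots$ be finite subsets with dense union. Then $\Wd(X)\prec(\bigoplus\Wd(V_n))_{\ell_\infty}$, and likewise for $\W$.
\item[2.] $B^*\prec\Wd(B)$ for every Banach space $B$.
\item[3.] If $\U\prec Z\prec\U$, then $Z$ is isomorphic to $\U$.
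\end{itemize}
\end{lem}
\begin{proof}
For 1, send $f$ to its sequence of restrictions. For a left inverse, take the pointwise limit on $\bigcup V_n$ along a free ultrafilter and extend by continuity. In the homogeneous case, use the representatives that vanish at a fixed point of $V_1$.

Item 2 is a theorem of Lindenstrauss \cite{Lin}.

Item 3 is Pe\l czy\'nski's decomposition method. Since $\U\prec Z$ and $\U\simeq\U\oplus\U$, we have $Z\simeq Z\oplus\U$. Writing $\U\simeq Z\oplus Y$ gives $\U\simeq\ell_\infty(Z)\oplus\ell_\infty(Y)\simeq Z\oplus\U$.
\end{proof}

\section{Models of finite metric spaces}
\subsection{Reduction to finite spaces}
\begin{dfn}
Let $(V,\varrho)$ be a finite metric space. A $K$-model of $V$ in $X$ consists of a finite set $S\subset X$ and linear maps
\[
E:\Wd(V)\to\Wd(X),\qquad T:\Wd(S)\to\Wd(V)
\]
such that $T(E\phi|_S)=\phi$ for all $\phi$, and $\|E\|\,\|T\|\le K$.
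\end{dfn}
This notion does not change when either distance is multiplied by a constant. We call a sequence of finite sets $S_n$ \emph{separated} if the neighbourhoods $\{x:\dist(x,S_n)<\diam S_n\}$ are pairwise disjoint.

\begin{prop}\label{sum}
Let $X$ be separable. Suppose there is $K$ such that every sequence of finite metric spaces $V_n$ has $K$-models $(S_n,E_n,T_n)$ in $X$ with $(S_n)$ separated. Then $\Wd(X)\simeq\U$. If we can also arrange $\diam S_n\le1$, then $\W(X)\simeq\U$.
\end{prop}
\begin{proof}
Normalize so that $\|T_n\|\le1$ and $\|E_n\|\le K$. Put $\delta_n=\diam S_n$ and
\[
\psi_n=\bigl(1-\dist(\cdot,S_n)/\delta_n\bigr)_+ .
\]
Given $\phi_n\in\Wd(V_n)$ of norm at most $1$, let $f_n$ be the representative of $E_n\phi_n$ that vanishes at a fixed point of $S_n$. Where $\psi_n>0$ we have $|f_n|\le2K\delta_n$, so $\Lip(\psi_nf_n)\le3K$.

At any point at most one $\psi_n$ is nonzero. Hence $f=\sum\psi_nf_n$ satisfies $\Lip(f)\le6K$ and $\|f\|_\infty\le2K\sup\delta_n$. It depends linearly on $(\phi_n)$, and $T_n(f|_{S_n})=\phi_n$. Therefore
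\[
\Bigl(\bigoplus\Wd(V_n)\Bigr)_{\ell_\infty}\prec\Wd(X).
\]

Now write $\U=B^*$ with $B$ separable, and let the $V_n$ be increasing finite subsets of $B$ with dense union. Items 1 and 2 of Lemma \ref{soft} give $\U\prec\Wd(X)$. Item 1 also gives $\Wd(X)\prec\U$, and item 3 concludes. When $\delta_n\le1$, the same argument applies to $\W(X)$.
\end{proof}

\subsection{The two ingredients of a model}
In this subsection and in sections 4 and 6, $V$ has $N$ points and is scaled so that
\[
1\le\varrho(a,b)\le D\qquad(a\ne b).
\]
The first ingredient is a motion of $N$ points in the plane.

\begin{lem}\label{braid}
Let $\delta(a,b)=\delta(b,a)>0$ be given for all $a\neq b$ in $V$. There are smooth $1$-periodic maps $P_a:\R\to\R^2$ with $\sum_aP_a=0$, and times $s_{ab}\in(0,1)$, such that
\[
|P_a(s)-P_b(s)|\ge\delta(a,b)\ \text{ for all }s,\qquad |P_a(s_{ab})-P_b(s_{ab})|=\delta(a,b).
\]
\end{lem}
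\begin{proof}
Let $\Delta=\max\delta$. Place the points on the horizontal axis at mutual distances at least $\Delta$. For a pair $\{a,b\}$, keep all points except $a$ fixed. Raise $a$ to height $\Delta$, move it horizontally until it is above $b$, lower it to height $\delta(a,b)$, and bring it back along the same path. All the required lower bounds hold during this motion.

Treat the pairs one after another within one period, stopping at each corner so that the parametrization is smooth. Finally subtract the centre of mass.
\end{proof}

The second ingredient is an averaging operator. Let $m$ and $J\ge2$ be integers and put $r_k=J^{-k}$. Suppose that to each word $c=(c_1,\dots,c_m)\in V^m$ we have attached a compact set $Z_c\subset X$ and a probability measure $\lambda_c$ on it, the sets $Z_c$ being pairwise disjoint. Let $\Ex$ denote the uniform average over $c\in V^m$, and define
\begin{equation}\label{T}
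Tf(a)=\frac1m\sum_{k=1}^m\frac1{r_k}\,\Ex\Bigl[\int f\,d\lambda_c\Bigm|c_k=a\Bigr].
\end{equation}
The operator $T$ maps constants to constants. For fixed $a\ne b$, put $\chi=N(1_{\{a\}}-1_{\{b\}})$. The variables $\chi(c_k)$ are independent, with mean zero and second moment $2N$, and
\begin{equation}\label{diff}
Tf(a)-Tf(b)=\frac1m\sum_{k=1}^m\frac1{r_k}\,\Ex\Bigl[\chi(c_k)\int f\,d\lambda_c\Bigr].
\end{equation}

\begin{lem}\label{label}
Suppose that $T:\Wd(X)\to\Wd(V)$ has norm at most $K_1$. Suppose also that $E:\Wd(V)\to\Wd(X)$ is linear, has norm at most $K_2$, and satisfies, up to one additive constant,
\begin{equation}\label{E}
E\phi=\sum_{k=1}^mr_k\phi(c_k)\quad\text{on }Z_c,\qquad c\in V^m.
\end{equation}
Then $V$ has a $(K_1+1)K_2$-model in $X$.
\end{lem}
\begin{proof}
Replace each $\lambda_c$ by a finitely supported probability measure on $Z_c$, moving mass by at most $r_m/2$. This changes each $Tf(a)$ by at most $\Lip(f)/2$, so the new operator has norm at most $K_1+1$. It depends only on the restriction of $f$ to the union $S$ of the supports. By McShane's extension theorem, it has the same bound on $\Wd(S)$.

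The conditional mean of \eqref{E} given $c_k=a$ is $r_k\phi(a)$ plus a number independent of $a$. Hence $TE\phi=\phi$ modulo constants.
\end{proof}

\section{A group of dimension five}
Let $G_0=\R\times\R^2\times\R^2$, with product
\[
(t,v,x)(t',v',x')=(t+t',\,v+v',\,x+x'+t'v).
\]
The left-invariant fields $\partial_t+v\cdot\nabla_x$, $\partial_{v_1}$, $\partial_{v_2}$ make $G_0$ a Carnot group of step two. A curve is horizontal if $\dot x=\dot t\,v$, and its speed is then $(\dot t^2+|\dot v|^2)^{1/2}$. Let $d$ be the Carnot--Carath\'eodory distance.

\begin{prop}\label{main}
There is an absolute constant $K$ such that every finite metric space has a $K$-model in $G_0$.
\end{prop}

\subsection{The distance}
For $p=(t,v,x)$ and $p'=(t',v',x')$, put
\[
\alpha(p,p')=x'-x-\tfrac12(t'-t)(v+v').
\]
Along a horizontal curve of length $\ell$ from $p$ to $p'$, we have $\alpha=\int\bigl(v(s)-\frac{v+v'}2\bigr)\dot t(s)\,ds$, and the bracket has norm at most $\ell/2$. Therefore
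\begin{equation}\label{low}
|t-t'|\le d(p,p'),\qquad|\alpha(p,p')|\le\tfrac12\,d(p,p')^2.
\end{equation}
When $t=t'$, we also have
\begin{equation}\label{up}
d(p,p')\le|v-v'|+4|x-x'|^{1/2}.
\end{equation}
To see this, first move $v$ to $v'$. Then write $x'-x=h^2e$ with $|e|=1$, and change successively $v$ by $he$, $t$ by $h$, $v$ by $-he$ and $t$ by $-h$. These four moves have total length $4h$ and add $h^2e$ to $x$.

\subsection{The curves}
Apply Lemma \ref{braid} with $\delta=\varrho^2$. Let $\Lambda\ge1$ bound the maps $P_a$ and their first three derivatives. Choose integers $J$ and $L$ such that
\begin{equation}\label{par}
J\ge8\Lambda+2D,\qquad L\ge8\Lambda\sqrt{N}+16\Lambda,
\end{equation}
and set $m=L^4$ and $\ell_k=Lr_k$. For $c\in V^m$ and $0\le t\le L$, define
\[
x_c(t)=\sum_{k=1}^mr_k^2\,P_{c_k}(t/\ell_k),\qquad\gamma_c(t)=\bigl(t,\dot x_c(t),x_c(t)\bigr).
\]
The curve $\gamma_c$ is horizontal, with speed $(1+|\ddot x_c|^2)^{1/2}$. Let $Z_c$ be its image, and let $\lambda_c$ be the image of normalized Lebesgue measure on $[0,L]$. The $j$-th summand $y_j$ of $x_c$ satisfies
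\begin{equation}\label{der}
|y_j|\le\Lambda r_j^2,\qquad|\dot y_j|\le\frac{\Lambda r_j}L=\frac{\Lambda\ell_j}{L^2},\qquad|\ddot y_j|\le\frac{\Lambda}{L^2},\qquad|y_j'''|\le\frac{\Lambda}{L^2\ell_j}.
\end{equation}

\begin{lem}\label{sep}
If $k$ is the first index at which $c$ and $c'$ differ, then
\[
d(Z_c,Z_{c'})\ge r_k\,\varrho(c_k,c'_k).
\]
\end{lem}
\begin{proof}
Put $\delta=r_k\varrho(c_k,c_k')$, so that $\delta\ge r_k$. Suppose that $d(\gamma_c(t),\gamma_{c'}(t'))<\delta$. By \eqref{low}, $h=|t-t'|<\delta$. Write $\alpha(\gamma_c(t),\gamma_{c'}(t'))=\alpha_1+\alpha_2+\alpha_3$, where
\begin{align*}
\alpha_1&=x_{c'}(t')-x_c(t'),\\
\alpha_2&=x_c(t')-x_c(t)-\tfrac12(t'-t)\bigl(\dot x_c(t)+\dot x_c(t')\bigr),\\
\alpha_3&=-\tfrac12(t'-t)\bigl(\dot x_{c'}(t')-\dot x_c(t')\bigr).
\end{align*}
The summands of index $j<k$ cancel in $\alpha_1$ and $\alpha_3$. Lemma \ref{braid} and \eqref{der} give
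\[
|\alpha_1|\ge\delta^2-4\Lambda J^{-2}r_k^2,\qquad|\alpha_3|\le2\Lambda L^{-1}\delta\,r_k.
\]
The term $\alpha_2$ is the error in the trapezoidal rule, and it vanishes if $h=0$. Otherwise the contribution of $y_j$ is at most $\min(h^3\|y_j'''\|_\infty,\,2h\|\dot y_j\|_\infty)$, so
\[
|\alpha_2|\le\frac{2\Lambda h^2}{L^2}\sum_j\min\Bigl(\frac h{\ell_j},\frac{\ell_j}h\Bigr)\le\frac{8\Lambda\delta^2}{L^2}.
\]
By \eqref{par} we obtain $|\alpha|\ge\delta^2/2$, which contradicts \eqref{low}.
\end{proof}

In particular the sets $Z_c$ are disjoint, so \eqref{E} defines a function on their union. If $c$ and $c'$ first differ at $k$, its values on $Z_c$ and $Z_{c'}$ differ by at most
\[
\Lip(\phi)\bigl(r_k\varrho(c_k,c_k')+2Dr_k/J\bigr)\le2\Lip(\phi)\,d(Z_c,Z_{c'}).
\]
Theorem \ref{ext} therefore gives a linear map $E:\Wd(V)\to\Wd(G_0)$ which satisfies \eqref{E} and whose norm is bounded by an absolute constant.

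\subsection{Estimation of the averaging operator}
\begin{lem}\label{avg}
The operator \eqref{T} has norm at most $6$.
\end{lem}
\begin{proof}
Let $\Lip(f)\le1$, put $f_c=f\circ\gamma_c$, and fix $a\ne b$. At the $k$-th scale, the points $a$ and $b$ meet at the times
\[
\Theta_k=\{\ell_k(s_{ab}+i):0\le i<J^k\}\subset(0,L).
\]
The function $\sigma_k(t)=t-\ell_k\,\#(\Theta_k\cap[0,t])$ vanishes at $0$ and $L$, and $|\sigma_k|\le\ell_k$. Integration by parts gives
\[
\int f\,d\lambda_c=J^{-k}\sum_{t\in\Theta_k}f_c(t)-\frac1L\int_0^L\sigma_kf_c'\,dt .
\]
Inserting this in the $k$-th term of \eqref{diff}, we get $Tf(a)-Tf(b)=I_1-I_2$, with
\begin{align*}
I_1&=\frac1m\sum_k\frac{J^{-k}}{r_k}\sum_{t\in\Theta_k}\Ex\bigl[\chi(c_k)f_c(t)\bigr],\\
I_2&=\frac1{mL}\int_0^L\Ex\Bigl[f_c'(t)\sum_k\frac{\sigma_k(t)}{r_k}\chi(c_k)\Bigr]dt.
\end{align*}

To bound $I_1$, pair each word $c$ having $c_k=a$ with the word $c'$ obtained by changing this letter to $b$. For $t\in\Theta_k$ we have
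\[
|x_c(t)-x_{c'}(t)|=r_k^2\varrho(a,b)^2,\qquad|\dot x_c(t)-\dot x_{c'}(t)|\le2\Lambda r_k/L\le r_k.
\]
By \eqref{up}, $|f_c(t)-f_{c'}(t)|\le5r_k\varrho(a,b)$. Hence $|I_1|\le5\varrho(a,b)$.

To bound $I_2$, we use independence twice. First,
\[
\Ex\Bigl|\sum_k\frac{\sigma_k(t)}{r_k}\chi(c_k)\Bigr|^2\le2NmL^2.
\]
Second, $\ddot x_c(t)=L^{-2}\sum_kP''_{c_k}(t/\ell_k)$ is a sum of independent vectors. They have mean zero because $\sum_aP_a=0$. Thus, for almost every $t$,
\begin{equation}\label{speed}
\Ex|f_c'(t)|^2\le1+\Ex|\ddot x_c(t)|^2\le1+m\Lambda^2L^{-4}\le2\Lambda^2.
\end{equation}
The Cauchy--Schwarz inequality and $m=L^4$ now give
\[
|I_2|\le\frac1m\bigl(2NmL^2\bigr)^{1/2}\bigl(2\Lambda^2\bigr)^{1/2}=\frac{2\Lambda\sqrt N}{L}\le1\le\varrho(a,b).\qedhere
\]
\end{proof}
Proposition \ref{main} now follows from Lemma \ref{label}.

\section{Carnot groups and their cones}
Let $G$ be a Carnot group with Lie algebra $\g_1\oplus\dots\oplus\g_s$. We carry the models from $G_0$ to $G$ in two steps.

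\begin{lem}\label{bilip}
Let $(S,E,T)$ be a $K$-model of $V$ in a Carnot group $G$. Let $\iota:S\to X$ be an embedding with distortion at most $\beta$, up to scaling. Then $V$ has a $C(G,\beta)K$-model in $X$ with underlying set $\iota(S)$.
\end{lem}
\begin{proof}
Use $f\mapsto T(f\circ\iota)$ as the left inverse. For the other map, extend $(E\phi|_S)\circ\iota^{-1}$ to $X$ by Theorem \ref{ext}.
\end{proof}

The next lemma is a finite version of averaging over an amenable group of isometries; compare \cite{CD}.

\begin{lem}\label{quot}
Let $s\ge2$, let $H$ be the exponential of a subspace of $\g_s$, and let $G'=G/H$. If $V$ has a $K$-model in $G'$, then it has a $2K$-model in $G$.
\end{lem}
\begin{proof}
The group $H$ is central. The projection $\pi:G\to G'$ is $1$-Lipschitz, and horizontal curves lift with the same length. Let $(S',E',T')$ be a model in $G'$, and choose a lift $\tilde p$ of each $p\in S'$. For each ordered pair $i=(p,q)$ in $S'$, there is $h_i\in H$ with $d(\tilde p,h_i\tilde q)=d(p,q)$.

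For a multi-index $n=(n_i)$ with $1\le n_i\le n_0$, put $h^n=\prod h_i^{n_i}$. Let $Pf(p)$ be the average of $f(h^n\tilde p)$ over all such $n$. Suppose that $\Lip(f)\le1$. For $i=(p,q)$,
\[
f(h^n\tilde p)-f(h^n\tilde q)=\bigl[f(h^n\tilde p)-f(h^nh_i\tilde q)\bigr]+\bigl[f(h^nh_i\tilde q)-f(h^n\tilde q)\bigr].
\]
The first bracket has modulus at most $d(p,q)$. The second telescopes in $n_i$, so its average has modulus at most
\[
n_0^{-1}d(e,h_i^{n_0})=n_0^{1/s-1}d(e,h_i).
\]
Hence $\|P\|\le2$ for large $n_0$. Moreover $P(g\circ\pi)=g$ on $S'$. The points $h^n\tilde p$, together with the maps $\phi\mapsto(E'\phi)\circ\pi$ and $T'P$, form the required model.
\end{proof}

\begin{prop}\label{carnot}
If $\dim\g_2\ge2$, every finite metric space has a $K(G)$-model in $G$.
\end{prop}
\begin{proof}
By repeated use of Lemma \ref{quot}, we may assume that $s=2$ and $\dim\g_2=2$.

We claim that $[\xi,\g_1]=\g_2$ for some $\xi\in\g_1$. Suppose not. Choose $\xi,\eta,\xi',\eta'\in\g_1$ such that $\zeta=[\xi,\eta]$ and $\zeta'=[\xi',\eta']$ are independent. Then $[\xi,\g_1]=[\eta,\g_1]=\R\zeta$ and $[\xi',\g_1]=[\eta',\g_1]=\R\zeta'$. This forces $[\xi,\eta']=[\xi',\eta]=0$. Consequently $[\xi+\xi',\g_1]$ contains both $\zeta$ and $\zeta'$, a contradiction.

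So there are $\xi,\eta_1,\eta_2\in\g_1$ such that $\zeta_i=[\xi,\eta_i]$, $i=1,2$, form a basis of $\g_2$. Write $[\eta_1,\eta_2]=a\zeta_1+b\zeta_2$. Replacing $\eta_1$ by $\eta_1-b\xi$ and $\eta_2$ by $\eta_2+a\xi$ leaves the $\zeta_i$ unchanged and makes $[\eta_1,\eta_2]=0$.

These vectors generate a copy of $G_0$ in $G$, compatible with the dilations. By homogeneity and compactness, the inclusion is bi-Lipschitz. Proposition \ref{main} and Lemma \ref{bilip} conclude the proof.
\end{proof}

We call $G$ a \emph{tangent cone} of $X$ if there are $o\in X$ and $\tau_j\to0$ such that $(X,\tau_j^{-1}d,o)$ converges to $(G,d_G,e)$ in the pointed Gromov--Hausdorff sense. Here $d_G$ may be any left-invariant distance that is bi-Lipschitz equivalent to the Carnot--Carath\'eodory distance. An \emph{asymptotic cone} is defined in the same way, with $\tau_j\to\infty$.

\begin{proof}[Proof of Theorem \ref{A}]
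Since $G$ is its own tangent cone, it suffices to treat $X$. Let $(V_n)$ be a sequence of finite metric spaces. Take a $K(G)$-model of $V_n$ in $G$, and translate it so that its underlying set $S$ satisfies $\dist(e,S)\ge4\diam S$.

For all large $j$, there is an embedding of $S\cup\{e\}$ into $(X,\tau_j^{-1}d)$ that sends $e$ to $o$ and changes distances by at most one percent. By Lemma \ref{bilip}, the image $S_n$ of $S$ carries a model of $V_n$, with a constant independent of $n$ and $j$. The neighbourhood of $S_n$ of radius $\diam S_n$ lies in an annulus
\[
\{x:a_n\tau_j<d(o,x)<b_n\tau_j\},
\]
where $0<a_n<b_n$ do not depend on $j$.

Choose $j=j(n)$ inductively so that these annuli are disjoint. When $\tau_j\to0$, we can also arrange $\diam S_n\le1$. Now apply Proposition \ref{sum}.
\end{proof}

\section{Banach spaces}
In a Banach space each scale can use its own three coordinates. The motions along the curves at different scales are then orthogonal.

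\begin{prop}\label{ban}
There is an absolute constant $K$ such that every finite metric space has a $K$-model in every infinite-dimensional Banach space $X$.
\end{prop}
\begin{proof}
Apply Lemma \ref{braid} with $\delta=\varrho$, and let $\Lambda\ge1$ bound the $|P_a'|$. Put
\[
w_a(s)=(\Lambda s,P_a(s))\in\R^3,\qquad\Gamma_a=w_a([0,1]).
\]
Then $|w_a'|\le2\Lambda$ and $|w_a(s_{ab})-w_b(s_{ab})|=\varrho(a,b)$. Also, for $a\neq b$,
\[
|w_a(s)-w_b(s')|\ge\max\bigl(\Lambda|s-s'|,\ \varrho(a,b)-\Lambda|s-s'|\bigr)\ge\tfrac12\varrho(a,b).
\]

Choose integers $m\ge32N\Lambda^2$ and $J\ge64mD$. By Dvoretzky's theorem \cite{AK}, there is a linear map $\iota:(\R^3)^m\to X$ with $|y|\le\|\iota y\|\le2|y|$, where $|y|$ is the Euclidean norm. By the Hahn--Banach theorem, there are linear maps $\pi_k:X\to\R^3$ with $\pi_k\iota y=y_k$ and $\|\pi_k\|\le\sqrt3$. For $c\in V^m$ and $s\in[0,1]^m$, put
\[
\gamma_c(s)=\iota\bigl(r_1w_{c_1}(s_1),\dots,r_mw_{c_m}(s_m)\bigr).
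\]
Let $Z_c$ be the image of $\gamma_c$, and let $\lambda_c$ be the image of Lebesgue measure. The sets $Z_c$ are pairwise disjoint.

\emph{The operator $T$.} Let $\Lip(f)\le1$, put $f_c=f\circ\gamma_c$, and fix $a\ne b$. With $\sigma(u)=u-1_{\{u>s_{ab}\}}$, integration by parts in $s_k$ gives
\[
\int f\,d\lambda_c=\int f_c|_{s_k=s_{ab}}\,ds-\int\sigma(s_k)\,\partial_kf_c\,ds.
\]
Insert this in the $k$-th term of \eqref{diff}. Pairing words as in Lemma \ref{avg} shows that the first integrals contribute at most $2\varrho(a,b)$ in total.

At each point where $f_c$ is differentiable, we have
\[
\Bigl|\sum_k\xi_k\,\partial_kf_c\Bigr|\le4\Lambda\Bigl(\sum_kr_k^2\xi_k^2\Bigr)^{1/2}\qquad(\xi\in\R^m).
\]
Take $\xi_k=r_k^{-1}\chi(c_k)\sigma(s_k)$. The second integrals then contribute at most $4\Lambda m^{-1}(2Nm)^{1/2}\le1$. Hence $\|T\|\le3$.

\emph{The operator $E$.} Let $\Lip(\phi)\le1$, with $\phi$ vanishing at a fixed point of $V$, so that $|\phi|\le D$. The closed $\frac18$-neighbourhoods of $\Gamma_a$ and $\Gamma_b$ are at distance at least $\varrho(a,b)/4$. By Theorem \ref{ext}, there is $\Phi:\R^3\to\R$, depending linearly on $\phi$, such that:
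\begin{itemize}
\item $\Phi=\phi(a)$ on the $\frac18$-neighbourhood of $\Gamma_a$;
\item $|\Phi|\le D$, and $\Lip(\Phi)\le C$ with $C$ absolute.
\end{itemize}
Let $\psi=\bigl(1-16\dist(\cdot,\bigcup_a\Gamma_a)\bigr)_+$, and define
\[
\Phi_k(x)=\Phi(\pi_kx/r_k),\qquad\psi_k(x)=\psi(\pi_kx/r_k),\qquad E\phi=\sum_{k=1}^mr_k\Phi_k\prod_{j<k}\psi_j.
\]
This function satisfies \eqref{E}. Its derivative along a line of unit speed is, almost everywhere,
\[
\sum_kr_k\Phi_k'\prod_{j<k}\psi_j+\sum_kr_k\Phi_k\Bigl(\prod_{j<k}\psi_j\Bigr)'.
\]
The function $\Phi_k$ is locally constant where $\psi_k>0$. So $\Phi_k'\ne0$ implies $\psi_k=0$, which removes all later terms from the first sum. That sum therefore has at most one nonzero term, and is bounded by $\sqrt3\,C$. The second sum is bounded by
\[
16\sqrt3\,D\sum_k\sum_{j<k}\frac{r_k}{r_j}\le\frac{32\sqrt3\,mD}J\le1.
\]
Thus $\|E\|\le\sqrt3\,C+1$, and Lemma \ref{label} applies.
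\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Dilate the models given by Proposition \ref{ban} so that they have diameter at most $1$, and translate them so that they are separated. Then apply Proposition \ref{sum}.
\end{proof}

\section{Consequences}
\begin{proof}[Proof of Corollary \ref{C}]
We know that $B^*\prec\Wd(X)$ for every separable Banach space $B$.

1. Take for $B$ a separable space without the approximation property \cite{En}. Then $B^*$ fails this property too, and hence so does $\Wd(X)$. Taking $B=\ell_2$ rules out the Dunford--Pettis property.

2. Taking $B=c_0$ shows that $\F(X)^{**}$ contains $\ell_\infty$. By local reflexivity, $\F(X)$ has no finite cotype. By the Maurey--Pisier theorem, it contains each $\ell_\infty^n$ almost isometrically; see \cite{AK} for both results.

A finite metric space $V$ embeds isometrically into some $\ell_\infty^n$. So there is an embedding $a\mapsto\mu_a$ of $V$ into $\F(X)$ with distortion $1+\varepsilon$. We may take the $\mu_a$ finitely supported, of total mass zero. With $\nu=\sum_a|\mu_a|$, the measures $(\nu+\mu_a)/\nu(X)$ are probability measures, and their Wasserstein distances are $\|\mu_a-\mu_b\|/\nu(X)$.

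3. Suppose that every Lipschitz map into $L_p$ splits as stated. We may require all three maps to vanish at a base point. By the closed graph theorem, the two pieces can then be chosen with Lipschitz constants at most $C$ times that of the map.

Let $I_1,\dots,I_n$ be disjoint intervals of length $t$. Give $V=\{\pm1\}^n$ the distance induced by the map
\[
F:V\to L_p,\qquad F(x)=\sum_ix_i1_{I_i}.
\]
Take a $K$-model of $V$ in $X$ with $\|T\|\le1$ and $\|E\|\le K$. These operators act on Banach-valued maps with the same norms, as one sees by composing with functionals. Split $EF$ and apply $T$. Up to a constant we get $F=g+h$, where $g:V\to L_{p_1}$ and $h:V\to L_{p_2}$ are $CK$-Lipschitz.

Now average over $x\in V$, and let $x^{(i)}$ be $x$ with its $i$-th sign changed. Then
\begin{align*}
\Ex\langle g(x),F(x)\rangle&=\tfrac12\,\Ex\langle g(x)-g(-x),F(x)\rangle\le CK\,(nt)^{1+1/p-1/p_1},\\
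\Ex\langle h(x),F(x)\rangle&=\tfrac12\sum_i\Ex\,x_i\langle h(x)-h(x^{(i)}),1_{I_i}\rangle\le CK\,n\,t^{1+1/p-1/p_2}.
\end{align*}
The left sides add up to $nt$. Therefore
\[
1\le CK\bigl((nt)^{1/p-1/p_1}+t^{1/p-1/p_2}\bigr).
\]
This is false for $t=n^{-1/2}$ and $n$ large.
\end{proof}

\section{Applications}
\subsection{Carnot--Carath\'eodory spaces}
Consider smooth vector fields satisfying H\"ormander's condition on a connected open set $\Omega\subset\R^n$, and give $\Omega$ the associated distance. Let $D^j(x)$ be the span at $x$ of their brackets of length at most $j$. A point is \emph{regular} if the dimensions of all the $D^j$ are constant near it. At a regular point, the tangent cone is a Carnot group with layers $D^j(x)/D^{j-1}(x)$ \cite{Mi,Be}. Theorem \ref{A} gives the following.

\begin{cor}
If $\dim D^2(x)\ge\dim D^1(x)+2$ at one regular point, then $\W(\Omega)\simeq\U$, and Corollary \ref{C} holds for $\Omega$.
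\end{cor}

\subsection{Nilpotent groups}
Let $\Gamma$ be a simply connected nilpotent Lie group with a left-invariant Riemannian metric, or a finitely generated torsion-free nilpotent group with a word metric. Let $\g$ be its Lie algebra, or that of its Malcev completion. By Pansu's theorem \cite{Pa}, the asymptotic cone of $\Gamma$ is a Carnot group with second layer $[\g,\g]/[\g,[\g,\g]]$.

\begin{cor}
If this layer has dimension at least two, then $\Wd(\Gamma)\simeq\U$, and Corollary \ref{C} holds for $\Gamma$.
\end{cor}

In particular, Corollary \ref{C} holds on a complete five-dimensional Riemannian manifold satisfying global doubling and the global $L_1$ Poincar\'e inequality. These are the strongest hypotheses used in \cite{Ba}.

\section{Appendix}
We explain why section 4 does not cover two basic cases. This is a limitation of the method, and we make no claim about the answer in these cases.

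In $\R^3$ one would use the curves $(t,x_c(t))$ with $x_c(t)=\sum_kr_kP_{c_k}(t/\ell_k)$. The term $mL^{-4}$ in \eqref{speed} then becomes $mL^{-2}$, and the bound for $I_2$ becomes
\[
\frac1m\bigl(2NmL^2\bigr)^{1/2}\bigl(1+m\Lambda^2L^{-2}\bigr)^{1/2}.
\]
This is at least $\Lambda\sqrt{2N}$ for every choice of $m$ and $L$, so the constant depends on $V$. Section 6 avoids this loss, but uses a dimension that grows with $V$.

In a real Heisenberg group the exponent $4$ is available, but the vertical direction is a line. Points on a line cannot pass each other, so Lemma \ref{braid} has no analogue there.

\end{document}
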